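\documentclass[11pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\centerline{\bf \Large Finiteness of surgeries on compact K\"ahler spaces}

\bigskip
\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract} \ We prove that every minimal model program for a generalized klt pair with big boundary on a compact K\"ahler space terminates. The dimension is arbitrary and no scaling is assumed. This follows from a finiteness theorem: only finitely many small modifications of a given space carry a fixed K\"ahler form to a current whose integrability threshold exceeds a fixed positive number. We apply this to the K\"ahler-Ricci flow twisted by a K\"ahler form, on any compact K\"ahler manifold. Its number of surgeries is bounded independently of the initial metric, even if the flow is restarted in an arbitrary K\"ahler class after each surgery. The same holds for the untwisted flow on several classes of non-algebraic manifolds.

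\section{Introduction}

Song and Tian \cite{SoT} conjectured that the K\"ahler-Ricci flow reaches a minimal model, or collapses, after finitely many divisorial contractions and flips. Part of this conjecture concerns the metric behavior at a single singular time. Song and Weinkove \cite{SW1, SW2} described it for the contraction of disjoint divisors $\mathbb{P}^{n-1}$ with normal bundle $\Oc(-k)$. The Gromov-Hausdorff limit at the first singular time has since been identified in general \cite{LZ, JS}.

This paper concerns the number of surgeries. The surgery that occurs is selected by the K\"ahler class, and every negative extremal ray is selected by some class. If the flow is never interrupted, the surgeries form a minimal model program \emph{with scaling}. Such programs were shown to terminate for projective klt pairs with big boundary in \cite{BCHM}. In the K\"ahler case this is due to Hacon-Xie \cite{HX} for big boundaries, and to Hacon-Wang \cite{HW} and Hu-Liu \cite{HL} for ordinary pairs.

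If the class may be chosen afresh after each surgery, finiteness becomes the problem of termination of arbitrary flips. Han-Qi-Zhuang \cite{HQZ} bounded the singularities in any projective program with big boundary, and Han-Liu-Zhuang \cite{HLZ} deduced termination for fivefolds of general type. Hashizume \cite{Ha} recently proved effective termination, in all dimensions, for projective klt pairs which are of general type or have big boundary. For K\"ahler spaces, the general results known to us on arbitrary flips stop at dimension four \cite{OA}. Here we treat the K\"ahler case with big boundary in all dimensions.

We need some terminology. Our K\"ahler spaces are compact, irreducible and normal. Resolutions are K\"ahler manifolds, and $H^{1,1}$ is real Bott-Chern cohomology. A \emph{generalized klt pair} $(X,\Delta+\beta)$ consists of a log resolution $p:W\to X$, a nef class $\beta\in H^{1,1}(W)$, and a simple normal crossing $\mathbb{R}$-divisor $B$ with coefficients less than $1$, such that $\Delta=p_*B\ge0$ and
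\begin{equation}\label{pair}
K_W+B+\beta=p^*L \quad\textrm{for some } L\in H^{1,1}(X).
\end{equation}
These data may be pulled back to higher resolutions. We call $L=K_X+\Delta+\beta$ the \emph{adjoint class}. The basic example is a manifold with $\Delta=0$ and a K\"ahler class $\beta$.

A \emph{surgery} is a diagram of bimeromorphic morphisms of K\"ahler spaces
\[
X\xrightarrow{\ f\ }Z\xleftarrow{\ f^+\ }X^+
\]
with the following properties. The map $f$ is not an isomorphism, $f^+$ contracts no divisor, and the pair induces an adjoint class $L^+$ on $X^+$. Moreover, $-L$ and $L^+$ become K\"ahler after adding the pull-back of a K\"ahler class of $Z$. The divisorial contractions and flips of single extremal rays are the \emph{elementary} surgeries.

We say that $X$ is \emph{cohomologically factorial} if it has rational singularities and $H^{1,1}(W)$ is spanned by $p^*H^{1,1}(X)$ and the exceptional divisors. This holds for manifolds and is preserved by elementary surgeries. For projective klt varieties it is equivalent to $\mathbb{Q}$-factoriality. Every generalized klt pair has a small cohomologically factorial modification (Section \ref{sectterm}), and bigness in the following theorem is measured on such a modification.

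\begin{theorem}\label{main}
Let $(X,\Delta+\beta)$ be a generalized klt pair on a K\"ahler space, with adjoint class $L$. Assume that $\Delta+\beta$ is big or, more generally, that some real linear combination of $\Delta+\beta$ and $L$ is big. Then:
\begin{enumerate}
\item[(i)] There is an integer $N$ such that every sequence of surgeries starting from $X$ has length at most $N$. In particular, every $L$-minimal model program terminates.
\item[(ii)] If $X$ is cohomologically factorial, only finitely many bimeromorphic maps $X\dashrightarrow Y$ are compositions of elementary surgeries.
\end{enumerate}
\end{theorem}

We deduce this from a statement which does not mention surgeries. Let $X$ be klt and cohomologically factorial. A \emph{small model} of $X$ is a cohomologically factorial K\"ahler space $Y$ with a bimeromorphic map $X\dashrightarrow Y$ which is an isomorphism in codimension one. We identify two small models if the induced map between them is an isomorphism. A K\"ahler form $\omega$ on $X$ gives a positive current $\omega_Y$ on $Y$, locally of the form $dd^cu$, where $dd^c\log|z|^2=\delta_0$ on $\mathbb{C}$. Write $\mu_Y=|\sigma|^{2/m}$ for the measure defined by a local generator $\sigma$ of $mK_Y$.

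\begin{theorem}\label{finite}
For every K\"ahler form $\omega$ on $X$, the set
\[
\Sm(\omega)=\{\textrm{small models } Y \textrm{ of } X \ | \ e^{-u}\in L^1_{\rm loc}(\mu_Y)\}
\]
is finite.
\end{theorem}

Since $\omega$ can be rescaled, the integrability threshold of $\omega_Y$ tends to zero along any sequence of distinct small models. The models need not be reachable from $X$ by surgeries. We do not know a reference for Theorem \ref{finite} even in the projective case.

We now return to the flow. Let $\chi\ge0$ be a smooth closed $(1,1)$-form on a compact K\"ahler manifold $X$ of dimension $n$, and consider
\begin{equation}\label{krf}
\frac{\partial}{\partial t}\omega=-\mathrm{Ric}(\omega)+\chi .
\end{equation}
The K\"ahler class moves in the direction $L=K_X+[\chi]$. At a non-collapsing singular time, the limiting class defines a bimeromorphic contraction $f:X\to Z$ \cite{HX}. The prescription of \cite{SoT} is to continue on the space $X^+$ of the corresponding surgery. Our result concerns the spaces produced by this prescription.

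\begin{theorem}\label{flow}
Assume one of the following:
\begin{enumerate}
\item[(a)] $\int_X\chi^n>0$;
\item[(b)] $\chi=0$ and the Albanese map of $X$ is generically finite onto its image;
\item[(c)] $\chi=0$ and $X$ is bimeromorphic to an irreducible hyperk\"ahler manifold with negative definite N\'eron-Severi lattice.
\end{enumerate}
Then the number of surgeries of (\ref{krf}) is bounded by a constant depending only on $X$ and $[\chi]$. The bound holds for all initial metrics, and remains valid if the flow is restarted in an arbitrary K\"ahler class after each surgery. Only finitely many spaces are reached by elementary surgeries.
\end{theorem}

The last assertion needs some hypothesis, since the blow-up of $\mathbb{P}^2$ at nine very general points has infinitely many $(-1)$-curves and hence infinitely many blow-down maps. We do not prove termination of arbitrary flips without a bigness assumption.

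The proof has two parts. In Sections \ref{sectlocal} and \ref{sectindex} we show that the curves on all members of $\Sm(\omega)$ have classes in one lattice. The idea of controlling denominators by a global integrability threshold is due to Han-Qi-Zhuang \cite{HQZ}. They count sections of line bundles and use the finite degree formula of Xu-Zhuang \cite{XZ} for algebraic singularities. Here the class is transcendental and the singularities need not be algebraic. We use Demailly's mass concentration \cite{D} in place of sections, and prove the required local inequality directly for analytic germs.

In Sections \ref{sectbase} and \ref{sectfinite} we show that the relevant flips cross only finitely many hyperplanes in $H^{1,1}(X)$. A line meets each hyperplane once, and a flip can be recovered from its hyperplane and its target. This reduces Theorem \ref{finite} to spaces with smaller $h^{1,1}$. We claim no priority over \cite{Ha} for the projective case of Theorem \ref{main}, or for steps that the two proofs may share.

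\section{Small models and extremal rays}\label{sectprelim}

Let $Y$ have rational singularities and let $q:W\to Y$ be a resolution. Then $q^*$ identifies $H^2(Y,\mathbb{R})$ and $H^{1,1}(Y)$ with the classes in $H^2(W,\mathbb{R})$ and $H^{1,1}(W)$ which vanish on contracted curves. A line bundle of degree zero on these curves has a power which descends to $Y$. See \cite[Section 12.1]{KM1} and \cite[Lemma 3.3]{HoP}.

By the negativity lemma, the exceptional divisors are linearly independent modulo pull-backs. So $Y$ is cohomologically factorial exactly when their number is $h^{1,1}(W)-h^{1,1}(Y)$. This condition does not depend on $W$. When it holds, $H^2(W,\mathbb{Q})$ is the direct sum of $q^*H^2(Y,\mathbb{Q})$ and the exceptional classes, and every reflexive sheaf of rank one on $Y$ is a $\mathbb{Q}$-line bundle. Thus $Y$ is strongly $\mathbb{Q}$-factorial in the sense of \cite{HX}.

We use two standard facts about closed positive $(1,1)$-currents.
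\begin{enumerate}
\item[(A)] Suppose $Y$ is cohomologically factorial, $T\ge0$ is a current on $W$, and $D$ is the exceptional $\mathbb{R}$-divisor for which the class of $T+[D]$ is a pull-back. Then $T+[D]$ is the pull-back of a positive current with local potentials. Indeed, its potentials are plurisubharmonic outside a set of codimension two in $Y$, and they extend by normality.
\item[(B)] If $f:Y\to Z$ is surjective with connected fibers, a positive current in a class $f^*\xi$ is the pull-back of a positive current in $\xi$. Indeed, its potentials over small open sets of $Z$ are constant on the fibers.
\end{enumerate}

For a prime divisor $E$ over $Y$, write $a_Y(E)$ for its log discrepancy and $\nu_E(T)$ for the generic Lelong number along $E$ of the pull-back of $T$. If $X$ is klt and $\tilde X$ is a fixed log resolution, then $a_X$ and $a_{\tilde X}$ are bounded by constant multiples of each other. Lelong numbers in a fixed class on $\tilde X$ are bounded, so Skoda's integrability theorem gives
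\begin{equation}\label{skoda}
\nu_E(T)\le C\,a_X(E)
\end{equation}
for all $E$ and all positive currents $T$ in that class. In particular $|\ord_ED|\le Ca_X(E)$ for a fixed $\mathbb{R}$-divisor $D$ on $\tilde X$.

From now until Section \ref{sectterm}, $X$ is klt and cohomologically factorial of dimension $n$, and $V=H^{1,1}(X)$ carries a fixed norm. Let $Y$ be a small model, with a common resolution $p:W\to X$, $q:W\to Y$. The two maps have the same exceptional divisors. Hence each $\xi\in H^2(X,\mathbb{R})$ determines a class $\xi_Y$ and numbers $\lambda_E(\xi)=\lambda^Y_E(\xi)$ by
\begin{equation}\label{lambda}
q^*\xi_Y=p^*\xi+\sum_{E\ {\rm exceptional}}\lambda_E(\xi)E .
\end{equation}
Put $\lambda_E=0$ for other $E$. The map $\xi\mapsto\xi_Y$ is an isomorphism of rational Hodge structures, and we use it to identify $H^{1,1}(Y)$ with $V$. A curve in $Y$ then defines an element of $H_2(X,\mathbb{Q})$ which vanishes on $H^{2,0}\oplus H^{0,2}$. This class is determined by its restriction to $V$.

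Writing $K$ for the canonical class, we have $\lambda_E(K)=a_X(E)-a_Y(E)$. The negativity lemma gives $\lambda_E(\xi)\ge0$ if $\xi$ is nef on $X$. Since $q^*\omega_Y=p^*\omega+\sum\lambda_E(\omega)[E]$ as currents,
\begin{equation}\label{crit}
Y\in\Sm(\omega)\quad\Longleftrightarrow\quad \lambda_E(\omega)<a_Y(E)\ \textrm{ for all } E .
\end{equation}
Equivalently, $p^*\omega$ defines a generalized klt pair on $Y$ with adjoint class $K+\omega$. In particular, $\Sm(\omega)$ depends only on the class of $\omega$ and its members are klt. Also $\Sm(\omega)\subset\Sm(\omega')$ if $\omega'$ and $\omega-\omega'$ are K\"ahler classes on $X$. The classes $C\|\xi\|\omega\pm\xi$ are nef on $X$, so
\begin{equation}\label{compare}
|\lambda_E(\xi)|\le C\|\xi\|\,a_Y(E),\qquad a_X(E)\le C\,a_Y(E),
\end{equation}
uniformly for $\xi\in V$, $Y\in\Sm(\omega)$ and all $E$.

\begin{lemma}\label{same}
Two small models with a common K\"ahler class are equal.
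\end{lemma}
\begin{proof}
Applying the negativity lemma in both directions, the pull-backs of the class to a common resolution agree. So the two projections contract the same curves. Their fibers are connected by chains of curves, and hence each projection factors through the other.
\end{proof}

We need the cone, contraction and flip theorems for K\"ahler spaces. In arbitrary dimension they are found in \cite{HX}, which builds on \cite{DHP, DHY, Fu, HPa}; see also \cite{HLX}. Write $\overline{NA}(Y)$ for the cone dual to the nef cone.

\begin{theorem}\label{mmp}
Let $L$ be the adjoint class of a generalized klt pair on a strongly $\mathbb{Q}$-factorial K\"ahler space $Y$ of dimension $n$.
\begin{enumerate}
\item[(i)] $\overline{NA}(Y)=\overline{NA}(Y)_{L\ge0}+\sum_j\mathbb{R}_{\ge0}[C_j]$, where the $C_j$ are rational curves spanning extremal rays, with $0<-L\cdot C_j\le2n$.
\item[(ii)] Each $L$-negative extremal ray $R$ has a contraction $f:Y\to Z$. This is a locally projective map with connected fibers onto a K\"ahler space with rational singularities. It contracts exactly the curves in $R$, we have $f^*H^{1,1}(Z)=R^\perp$, and $-L+f^*\theta$ is K\"ahler for some K\"ahler class $\theta$ on $Z$.
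\item[(iii)] If $f$ is small, its flip $Y\to Z\leftarrow Y^+$ exists. It is a surgery, and $Y^+$ has rational singularities.
\end{enumerate}
\end{theorem}

If $f$ is bimeromorphic and contracts a prime divisor $E$, then $E\cdot R<0$. So $E$ is the whole exceptional locus, and $h^{1,1}(Z)=h^{1,1}(Y)-1$. For a flip, $L^+$ is not a pull-back from $Z$, so $h^{1,1}(Y^+)\ge h^{1,1}(Y)$. Counting exceptional divisors shows that both operations preserve cohomological factoriality.

Write $b_Y(E)$ for the log discrepancy of a pair on $Y$, which is one minus the coefficient of $E$ in the divisor $B$ of (\ref{pair}). For any surgery, the negativity lemma shows that on a common resolution
\begin{equation}\label{mono}
L-L^+=\sum_E\big(b_{Y^+}(E)-b_Y(E)\big)E \quad\textrm{is effective, nonzero and exceptional over } Y^+.
\end{equation}

An \emph{extremal curve} is a curve which spans an extremal ray and has least degree among the curves in that ray. By Theorem \ref{mmp}(i), an extremal curve $C$ satisfies
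\begin{equation}\label{length}
L'\cdot C\ge-2n
\end{equation}
for the adjoint class $L'$ of \emph{every} generalized klt pair on $Y$.

\section{The local estimate}\label{sectlocal}

Let $(Y,y)$ be a complex analytic klt germ of dimension $n$, with local ring $(R,\fm)$. We call a formal product $\prod\fa_i^{t_i}$ of nonzero ideals klt if the pair it defines is klt near $y$. Write $\lct$ for the log canonical threshold at $y$, and $e$ for the Hilbert-Samuel multiplicity.

\begin{proposition}\label{local}
Let $\pi:(\tilde Y,\tilde y)\to(Y,y)$ be a Galois cover of normal germs, of degree $d$, which is unramified in codimension one. Then there is an $\fm$-primary ideal $\fc\subset R$ with
\[
\lct(\fc)^n\,e(\fc)\le 6(3n)^n/d .
\]
\end{proposition}

For algebraic germs a sharp form follows from \cite{XZ}. Our proof uses the interpolation of filtrations from that paper, and specialization and colengths as in \cite{BL}. Invariance comes from strict convexity, as in Kempf's theory of optimal destabilization.

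We use the Koll\'ar-Shokurov connectedness theorem and inversion of adjunction \cite[Theorems 5.48 and 5.50]{KM2}. Their proofs rest on relative Kawamata-Viehweg vanishing, which holds for projective morphisms of analytic spaces (see \cite{Fu}). We start with a special case of the summation formula of Musta\c{t}\u{a} and Takagi \cite{Mu, Ta}, with a proof valid for analytic germs.

\begin{lemma}\label{sum}
Let $\fb$ be a formal product of ideals. If $\fb\cdot(\fa_1+\fa_2)^t$ is klt, then $\fb\cdot\fa_1^s\fa_2^{t-s}$ is klt for some $s\in[0,t]$.
\end{lemma}
\begin{proof}
Take a projective log resolution $q:W\to Y$ of all the ideals, including $\fa_1+\fa_2$. Let $B$, $F$ and $F+M_i$ be the divisors of $\fb$, $\fa_1+\fa_2$ and $\fa_i$. Then $M_1$ and $M_2$ are disjoint. Put
\[
B_s=-K_{W/Y}+B+tF+sM_1+(t-s)M_2 .
\]
We consider only components which meet $q^{-1}(y)$. By hypothesis, every component with coefficient at least $1$ belongs to $M_1$ or $M_2$. Let $I_i$ be the closed set of $s$ for which $M_i$ has such a component.

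The divisor $-(K_W+B_s)$ is $q$-nef, and $q_*B_s\ge0$. The connectedness theorem therefore shows that $I_1\cap I_2=\emptyset$. Since $0\notin I_1$ and $t\notin I_2$, these sets do not cover $[0,t]$.
\end{proof}

By repeated use of the lemma, any factor $\fa^t$ of a klt product can be replaced by a product of powers of given generators of $\fa$, with exponents summing to $t$.

\begin{lemma}\label{invariant}
If a finite group $G$ acts on $(Y,y)$, there is a $G$-invariant $\fm$-primary ideal $\fb$ with $\lct(\fb)^ne(\fb)\le6(3n)^n$.
\end{lemma}
\begin{proof}
Let $k$ be a large integer and put $\ell=\binom{n+k-1}{n}$.

\emph{Step 1.} Choose a holomorphic arc $z(s)$ with $z(0)=y$ and $z(s)\in Y_\reg$ for $s\ne0$. Let $I$ be the ideal of germs $F$ on $Y\times\mathbb{C}$ such that $F(\cdot,s)$ vanishes to order at least $k$ at $z(s)$ for small $s\neq0$. The quotient by $I$ is a finite torsion-free $\mathbb{C}\{s\}$-module of rank $\ell$. Hence $\fa=I|_{s=0}$ has colength $\ell$.

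Suppose $f_i\in\fa$ and $\prod f_i^{t_i}$ is klt. Lift $f_i$ to $F_i\in I$. By inversion of adjunction, $\prod F_i^{t_i}$ is klt near $(y,0)$. Blowing up the graph of the arc, which has codimension $n$, gives $\sum t_i\le n/k$.

\emph{Step 2.} Choose $N$ with $\fm^N\subset\fa$. A \emph{weight} is a function $w:R\to[0,1]$ whose superlevel sets $\{w\ge c\}$, $0\le c\le1$, are vector subspaces containing $\fm^N$. Call $w$ \emph{admissible} if
\[
\sum t_iw(f_i)\le n/k\quad\textrm{whenever }\prod f_i^{t_i}\textrm{ is klt}.
\]
By Step 1, the indicator function of $\fa$ is admissible.

A basis $e_j$ of $R/\fm^N$ is \emph{diagonal} for $w$ if $w(\sum c_je_j)=\min_{c_j\ne0}w(e_j)$. Any two weights $w,w'$ have a common diagonal basis, because any two flags do. Let $w''$ be the weight which is diagonal in this basis and has $w''(e_j)=\frac12(w(e_j)+w'(e_j))$.

If $w$ and $w'$ are admissible, so is $w''$. To see this, lift the $e_j$ to $R$ and let $\prod f_i^{t_i}$ be klt. The function $f_i$ lies in the ideal generated by the $e_j$ which occur in it and by generators of $\fm^N$. Each of these generators $h$ satisfies
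\[
w''(f_i)\le w''(h)=\tfrac12(w(h)+w'(h)).
\]
By Lemma \ref{sum}, we can replace each $f_i^{t_i}$ by a product of powers of these generators. Admissibility of $w$ and $w'$ then gives the required inequality for $w''$.

Define $\mathcal{E}(w)=\sum_j(1-w(e_j))^2$, using any diagonal basis. Then
\[
\mathcal{E}(w)+\mathcal{E}(w')-2\mathcal{E}(w'')=\tfrac12\sum_j(w(e_j)-w'(e_j))^2\ge\tfrac12\sup|w-w'|^2 .
\]
So a minimizing sequence of admissible weights converges uniformly. The limit is an admissible weight minimizing $\mathcal{E}$, and the same inequality shows that it is the only one. This minimizer $w$ is therefore $G$-invariant. Since $\mathcal{E}(w)\le\ell$, the subspace $\{w\ge1/2\}$ has codimension at most $4\ell$. Let $\fb_0$ be the ideal it generates. By Lemma \ref{sum}, $\lct(\fb_0)\le2n/k$.

\emph{Step 3.} Fix an integer $A\ge\max(1,\lct(\fm)/n)$. Fix $\delta\in(0,1)$ so that $\fm^{\lceil\delta k\rceil}$ has colength at most $\ell$ for all large $k$. Put
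\[
\fb=(\fb_0\cap\fm^{\lceil\delta k\rceil})+\fm^{Ak}.
\]
This ideal is $G$-invariant and has colength at most $5\ell$. By Lemma \ref{sum}, $\lct(\fb)\le3n/k$.

Finally we use the asymptotic Lech inequality \cite[Lemma 13]{BL}. In an analytically irreducible Noetherian local domain with algebraically closed residue field, it gives
\[
e(\fb)\le(1+o(1))\,n!\,\mathrm{length}(R/\fb)\qquad(k\to\infty),
\]
uniformly for $\fm^{Ak}\subset\fb\subset\fm^{\lceil\delta k\rceil}$. Thus $e(\fb)\le6k^n$ for large $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
The germ $\tilde Y$ is klt. Apply Lemma \ref{invariant} to $\tilde Y$ and the Galois group to obtain $\fb$. Put $m=d!$ and $\fc=\fb^m\cap R$. For $f\in\fb$, the $j$th elementary symmetric function of the conjugates of $f$ lies in $\fb^j\cap R$. It follows that $\fb^m$ and $\pi^*\fc$ have the same integral closure. Hence $\lct(\fc)=\lct(\fb)/m$ and $d\,e(\fc)=m^ne(\fb)$.
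\end{proof}

\section{Estimates on the denominators of curve classes}\label{sectindex}

We now prove a global inequality in the opposite direction, by the method of \cite{D}.

\begin{lemma}\label{mass}
There is a constant $c=c(X,\omega)>0$ such that $\lct(\fc)^ne(\fc)\ge c$ for all $Y\in\Sm(\omega)$, all $y\in Y$ and all $\fm_y$-primary ideals $\fc$.
\end{lemma}
\begin{proof}
Choose generators $g=(g_1,\ldots,g_n)$ of a minimal reduction of $\fc$. They define a finite map of degree $e(\fc)$ from a small neighborhood $U$ of $y$ onto a ball. We may assume that $\omega_Y=dd^cu$ near $\overline U$. We work on a common resolution $W$, where
\[
dd^cu=p^*\omega+[D],\qquad D=\sum\lambda_E(\omega)E\ge0 .
\]
Fix $t>0$ with $t^ne(\fc)<\int_X\omega^n$. For $s>0$, put $\psi_s=t\log(|g|^2+s)$. Let $\mu_s$ be the measure $(dd^c\psi_s)^n$ on $q^{-1}(U)$, extended by zero. It has bounded density, and its mass is at most $t^ne(\fc)$. Since $p^*\omega$ is semipositive and big, \cite{EGZ} gives a bounded $p^*\omega$-plurisubharmonic solution of
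\[
(p^*\omega+dd^c\varphi_s)^n=c_s\mu_s,\qquad\sup_W\varphi_s=0,
\]
where the normalizing constant satisfies $c_s>1$.

Choose $C_0$ independent of $s$ so that $u+\varphi_s<\psi_s+C_0$ near the boundary of $q^{-1}(U)$. The function $v=\max(u+\varphi_s,\psi_s+C_0)$ is bounded and plurisubharmonic. By Stokes' theorem, $(dd^cv)^n$ and $\mu_s$ have the same mass. Let $O=\{u+\varphi_s>\psi_s+C_0\}$. The standard inequality for the Monge-Amp\`ere measure of a maximum, applied away from $D$, gives
\[
(dd^cv)^n\ge c_s1_O\,\mu_s+(1-1_O)\mu_s .
\]
Hence $\mu_s(O)=0$. The density of $\mu_s$ is positive almost everywhere on $q^{-1}(U)$, so $u+\varphi_s\le\psi_s+C_0$ there.

Let $\varphi$ be a subsequential $L^1$ limit of $\varphi_s$ as $s\to0$. Then $u+\varphi\le t\log|g|^2+C_0$. For every $E$ with center $y$, the inequalities (\ref{skoda}) and (\ref{compare}) give
\[
t\ord_E\fc\le\lambda_E(\omega)+\nu_E(p^*\omega+dd^c\varphi)\le C\,a_Y(E),
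\]
with $C=C(X,\omega)$. Thus $\lct(\fc)\ge t/C$, and we may take $c=C^{-n}\int_X\omega^n$.
\end{proof}

\begin{proposition}\label{lattice}
There is a positive integer $r=r(X,\omega)$ such that $r\xi_Y$ is integral for all $\xi\in H^2(X,\mathbb{Z})$ and all $Y\in\Sm(\omega)$. Consequently, a bounded subset of $V^*$ contains only finitely many classes of curves on members of $\Sm(\omega)$.
\end{proposition}
\begin{proof}
Let $U$ be a small conical neighborhood of $y\in Y$. A cyclic quotient of $H_1(U_\reg,\mathbb{Z})$ of order $d$ defines a cover of $U_\reg$. By the Grauert-Remmert extension theorem, this gives a cover of germs as in Proposition \ref{local}. Lemma \ref{mass} then bounds $d$ uniformly. Hence the finitely generated group $H_1(U_\reg,\mathbb{Z})$ is killed by an integer $r=r(X,\omega)$. So $H^1(U_\reg,\mathbb{Z})=0$, and $r$ kills the torsion of $H^2(U_\reg,\mathbb{Z})$.

Let $j:Y_\reg\to Y$ be the inclusion. We have $j_*\mathbb{Z}=\mathbb{Z}$ and $R^1j_*\mathbb{Z}=0$. The Leray spectral sequence gives an exact sequence
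\begin{equation}\label{leray}
0\to H^2(Y,\mathbb{Z})\to H^2(Y_\reg,\mathbb{Z})\to H^0(Y,R^2j_*\mathbb{Z}),
\end{equation}
and likewise over $\mathbb{Q}$.

The manifolds $X_\reg$ and $Y_\reg$ agree outside analytic sets of codimension two, so they have the same $H^2$. Thus $\xi$ gives a class $\xi'\in H^2(Y_\reg,\mathbb{Z})$, which agrees rationally with $\xi_Y$. Since $U$ is contractible, $\xi'$ is torsion on $U_\reg$. By (\ref{leray}), $r\xi'$ extends to an integral class on $Y$, and this class agrees rationally with $r\xi_Y$.

For the last assertion, the curve classes lie in the lattice $r^{-1}H_2(X,\mathbb{Z})$ modulo torsion. They also lie in the annihilator of $H^{2,0}\oplus H^{0,2}$, which maps isomorphically to $V^*$.
\end{proof}

\section{Divisorial contractions and fibrations}\label{sectbase}

This section supplies the induction step for Theorem \ref{finite}. Put $L=K+\frac12\omega$. Fix $\tau>\frac12$ and $\gamma\in V^*$ with $L\cdot\gamma<0$. Let $\mathcal{T}$ be the set of $Y\in\Sm(\tau\omega)$ on which $\gamma$ spans an extremal ray whose contraction $f:Y\to Z$ is divisorial or of fiber type. Suppose that $\mathcal{T}$ is nonempty. Fix one member $f_0:Y_0\to Z_0$, and a K\"ahler form $\theta$ on $Z_0$.

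\begin{lemma}\label{bases}
For $Y\in\mathcal{T}$, the space $Z$ is cohomologically factorial and is a small model of $Z_0$. Moreover $(f_0^*\theta)_Y=f^*\theta_Z$ as currents, and $Z$ determines $Y$.
\end{lemma}
\begin{proof}
Suppose first that one member is bimeromorphic and contracts a divisor $E$. Then $E\cdot\gamma<0$. On every member, all curves in the ray of $\gamma$ therefore lie in $E$. So every $f$ is divisorial and contracts $E$. The first assertion follows in this case.

Otherwise every $f$ is of fiber type. A general fiber of $f$ is normal and projective. A general complete intersection curve in it avoids any given analytic subset of codimension two in $Y$. Such a curve is thus also a curve in $Y_0$, with the same class, and $f_0$ contracts it. These curves join general pairs of points in the fiber. By symmetry, $f$ and $f_0$ have the same general fibers. They induce a bimeromorphic map $Z_0\dashrightarrow Z$.

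Let $P\subset Z_0$ be a prime divisor, and choose a prime divisor $Q\subset Y_0$ mapping onto $P$. Then $Q\cdot\gamma=0$. By (B), the current $[Q_Y]$ is the pull-back of a nonzero positive current with local potentials, supported in $f(Q_Y)$. Hence $f(Q_Y)$ is a divisor, and it is the image of $P$. By symmetry, $Z_0\dashrightarrow Z$ is an isomorphism in codimension one.

To prove that $Z$ is cohomologically factorial, let $\alpha$ be a K\"ahler form on a resolution $\pi:\tilde Z\to Z$. Pull it back to a resolution of $Y$ which maps to $\tilde Z$. By (A), we obtain a positive current $T$ on $Y$ with local potentials and no mass on divisors. It vanishes on a general curve as above, so its class is in $\gamma^\perp$. By (B), $T=f^*S$. The current $S$ agrees with $\alpha$ on a Zariski open set and has no mass on divisors. Hence $\pi^*S-\alpha$ is an exceptional $\mathbb{R}$-divisor. Since K\"ahler classes span $H^{1,1}(\tilde Z)$, the first assertion is proved.

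In both cases, the class of $(f_0^*\theta)_Y$ is in $\gamma^\perp$. So this current is the pull-back of a current on $Z$ which agrees generically with $\theta$ and has no mass on divisors. That current is $\theta_Z$.

Finally, suppose that $Y$ and $Y'$ have the same $Z$. By what we have just shown, a K\"ahler class $\theta'$ on $Z$ has the same pull-back in $V$ from both. For large $m$, the class $-L+mf^*\theta'$ is K\"ahler on both, and Lemma \ref{same} applies.
\end{proof}

\begin{lemma}\label{descend}
The space $Z_0$ is klt, and there is an $\ve>0$ such that $Z\in\Sm(\ve\theta)$ for all $Y\in\mathcal{T}$.
\end{lemma}
\begin{proof}
Let $u$ and $v$ be local potentials of $\omega_Y$ and $\theta_Z$. By Lemma \ref{bases}, the function $v\circ f$ has divisorial singularities on a common resolution of $X$, $Y$ and $Y_0$, with coefficients
\[
\lambda_E^Y(f_0^*\theta)-\lambda_E^{Y_0}(f_0^*\theta).
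\]
The second term is the order along $E$ of a fixed divisor. By (\ref{skoda}) and (\ref{compare}), the coefficients are at most $Ca_Y(E)$, with $C$ independent of $Y$. Also $\frac12\lambda^Y_E(\omega)<a_Y(E)/(2\tau)$. Choose $\ve>0$ with $C\ve+1/(2\tau)<1$. Then
\begin{equation}\label{upstairs}
e^{-u/2-\ve v\circ f}\in L^1_{\rm loc}(\mu_Y).
\end{equation}

Let $U$ be a small open set in $Z$. Since $-L$ is K\"ahler over $Z$, the $\mathbb{Q}$-line bundle $-K_Y$ has a singular metric of nonnegative curvature on $f^{-1}(U)$, with local weights $u/2+O(1)$. We regard this metric as a measure $\nu$, locally comparable to $e^{-u/2}\mu_Y$. We claim that
\begin{equation}\label{direct}
f_*\nu=e^{-\psi}\mu_Z,\qquad\textrm{with $\psi$ plurisubharmonic on } U_\reg .
\end{equation}

Take a projective log resolution $q:W\to Y$, and put $F=\lceil K_{W/Y}\rceil$. This divisor is effective and exceptional. The line bundle $M=\Oc(F-K_W)$ is the sum of $-q^*K_Y$ and an effective $\mathbb{Q}$-divisor. So it has a singular metric $h$ of nonnegative curvature for which the canonical section $s_F$ of $K_W+M$ satisfies $|s_F|_h^2=q^*\nu$. This section is locally square integrable and generates $(fq)_*\Oc(F)=\Oc_U$. Over $U_\reg$ we therefore have
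\[
(fq)_*\big(K_{W/Z}\otimes M\otimes\mathcal{I}(h)\big)=K_Z^{-1},
\]
and the fiberwise $L^2$ metric on this line bundle is $f_*\nu$. For a projective surjective map of complex manifolds, the $L^2$ metric on such a direct image has nonnegative curvature \cite{PT}, \cite[Theorem 21.1]{HPS}. This proves (\ref{direct}).

By normality, $\psi$ is locally bounded above on $U$. Hence $\mu_Z$ is locally bounded by a multiple of $f_*\nu$. Now (\ref{upstairs}) gives $e^{-\ve v}\in L^1_{\rm loc}(\mu_Z)$. Taking $Y=Y_0$ shows in particular that $Z_0$ is klt.
\end{proof}

\section{Finiteness of small models}\label{sectfinite}

We prove Theorem \ref{finite} by induction on $h^{1,1}(X)$, in all dimensions at once. If $h^{1,1}(X)=0$, then $X$ is a point.

The curves on all small models have classes in the countable set $H_2(X,\mathbb{Q})$. Replacing $\omega$ by a smaller, very general K\"ahler class only enlarges $\Sm(\omega)$. We may therefore assume that $L=K+\frac12\omega$ satisfies
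\begin{equation}\label{generic}
L\cdot C\ne0\quad\textrm{for every curve $C$ on every small model.}
\end{equation}

\begin{lemma}\label{walls}
There is a $\tau\in(\frac12,1)$ such that $\Sm:=\Sm(\tau\omega)$ has the following properties.
\begin{enumerate}
\item[(i)] Every $L$-flip of a member of $\Sm$ belongs to $\Sm$.
\item[(ii)] The set $\Gamma$ of classes of $L$-negative extremal curves on members of $\Sm$ is finite.
\item[(iii)] The class $L$ is nef on at most one member of $\Sm$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C$ be an $L$-negative extremal curve on a member of $\Sm(\frac12\omega)$. Suppose first that $\omega\cdot C\ge0$. Then $K\cdot C<0$, and (\ref{length}) gives $\frac12\omega\cdot C<-K\cdot C\le2n$. Let $\omega'$ be a class such that $\omega'$ and $\frac12\omega-\omega'$ are K\"ahler on $X$. Applying (\ref{length}) to $K+\omega'$ and $K+\frac12\omega-\omega'$ gives
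\[
-2n\le\omega'\cdot C\le4n .
\]
The classes $\omega'$ fill an open subset of $V$. By Proposition \ref{lattice}, these curves $C$ have finitely many classes. So we can choose $\tau\in(\frac12,1)$ with $(K+\tau\omega)\cdot C<0$ for all of them. The same inequality is automatic when $\omega\cdot C<0$. Thus every $L$-flip of a member of $\Sm$ is also a $(K+\tau\omega)$-flip, and (i) follows from (\ref{mono}).

Choose $\rho>0$ so that $\frac12\omega+\eta$ and $(\tau-\frac12)\omega-\eta$ are K\"ahler on $X$ whenever $\|\eta\|\le\rho$. For such $\eta$, the class $L+\eta$ is the adjoint class of a generalized klt pair on every $Y\in\Sm$. By (\ref{length}), each extremal curve on $Y$ satisfies
\begin{equation}\label{norm}
\rho\,\|C\|_{V^*}\le L\cdot C+2n .
\end{equation}
Hence the extremal curves with $L\cdot C\le1$ have finitely many classes, by Proposition \ref{lattice}. This proves (ii).

Suppose that $L$ is nef but not K\"ahler on $Y\in\Sm$. There are classes $\eta_k\to0$ with $L+\eta_k$ not nef, and hence extremal curves $C_k$ with $0\le L\cdot C_k<-\eta_k\cdot C_k$. By (\ref{norm}), $L\cdot C_k\to0$. The $C_k$ then have finitely many classes, which contradicts (\ref{generic}). So $L$ is K\"ahler wherever it is nef, and (iii) follows from Lemma \ref{same}.
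\end{proof}

Call $Y\in\Sm$ \emph{final} if $L$ is nef on $Y$, or if $Y$ has an $L$-negative extremal contraction which is divisorial or of fiber type.

\begin{lemma}\label{final}
There are finitely many final models.
\end{lemma}
\begin{proof}
By Lemma \ref{walls}, it suffices to show that the set $\mathcal{T}$ of Section \ref{sectbase} is finite for each $\gamma\in\Gamma$. By Lemmas \ref{bases} and \ref{descend}, $\mathcal{T}$ injects into the set $\Sm(\ve\theta)$ of small models of $Z_0$. This set is finite by induction, since $h^{1,1}(Z_0)=h^{1,1}(X)-1$.
\end{proof}

\begin{lemma}\label{back}
Let $Y\to Z\leftarrow Y^+$ be the $L$-flip of a ray spanned by $\gamma\in\Gamma$. Then $f^+$ contracts exactly the curves whose class is a negative multiple of $\gamma$, and such curves exist. Moreover, $Y$ is determined by $Y^+$ and $\gamma$.
\end{lemma}
\begin{proof}
Both $f^*$ and $(f^+)^*$ identify $H^{1,1}(Z)$ with $\gamma^\perp\subset V$, and they do so in the same way. Hence a curve is contracted by $f^+$ if and only if its class is a multiple of $\gamma$. The multiple is negative because $L$ is positive on contracted curves. The map $f^+$ is not an isomorphism because $L\notin\gamma^\perp$.

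Thus $Y^+$ and $\gamma$ determine $Z$. For a K\"ahler class $\theta$ on $Z$ and all large $m$, the class $-L+m(f^+)^*\theta$ is K\"ahler on $Y$. By Lemma \ref{same}, this determines $Y$.
\end{proof}

\begin{lemma}\label{forward}
Every $Y\in\Sm$ reaches a final model by at most $|\Gamma|$ successive $L$-flips.
\end{lemma}
\begin{proof}
Choose a K\"ahler class $H$ on $Y$ so that the numbers $t_\gamma=-H\cdot\gamma/L\cdot\gamma$ are different for non-proportional $\gamma\in\Gamma$. We follow the line $H+tL$, starting with $Y_1=Y$ and $t_0=0$.

Suppose that $Y_j\in\Sm$ is not final and that $H+t_{j-1}L$ is nef on $Y_j$. Let $t_j<\infty$ be the largest $t$ for which $H+tL$ is nef on $Y_j$. The class $H+t_jL$ vanishes on one of the finitely many $L$-negative extremal rays, for otherwise the cone theorem would allow $t_j$ to increase. Let $\gamma_j\in\Gamma$ span this ray, so that $t_j=t_{\gamma_j}$.

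The contraction of the ray is small, since $Y_j$ is not final. Let $Y_{j+1}\in\Sm$ be its flip. The class $H+t_jL$ has the same pull-back to a common resolution from $Y_j$ and from $Y_{j+1}$. Nefness can be checked on a resolution \cite{DHP}, so this class is nef on $Y_{j+1}$ and we may continue.

If $t_{j+1}=t_j$, then $\gamma_{j+1}$ is a positive multiple of $\gamma_j$. By Lemma \ref{back}, $Y_{j+1}$ also contains a curve whose class is a negative multiple of $\gamma_j$. This is impossible on a K\"ahler space. Hence $t_1<t_2<\cdots$, and these numbers lie in a set with at most $|\Gamma|$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $m$ be the number of final models. By Lemma \ref{back}, each member of $\Sm$ is an $L$-flip of at most $|\Gamma|$ members. Lemma \ref{forward} gives
\[
|\Sm(\omega)|\le|\Sm|\le m\,\big(1+|\Gamma|+\cdots+|\Gamma|^{|\Gamma|}\big).\qedhere
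\]
\end{proof}

\section{Termination}\label{sectterm}

We first treat elementary surgeries.

\begin{proposition}\label{elementary}
Under the hypotheses of Theorem \ref{main}, suppose that $X$ is cohomologically factorial. Then there are only finitely many sequences of elementary surgeries starting from $X$.
\end{proposition}
\begin{proof}
The push-forward of a big class is big, so the hypotheses are preserved by elementary surgeries. By K\"onig's lemma, it suffices to show that there is no infinite sequence, and that $X$ has finitely many $L$-negative extremal rays.

Write $\zeta=L-K$ for the class of $\Delta+\beta$, and let $\xi=s\zeta+tL$ be big. Since $\zeta$ is pseudo-effective, we may assume $s\ge0$. On every model, the negativity lemma gives $b_Y\le a_Y$. In particular the underlying spaces are klt.

Divisorial contractions lower $h^{1,1}$. So if an infinite sequence exists, we may assume that it consists of flips. Let $Y$ be one of its terms. On $X$ we have $a_X\le Cb_X$, as one sees on a fixed log resolution. By (\ref{mono}),
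\[
C^{-1}a_X\le b_X\le b_Y\le a_Y .
\]
Since $\lambda_E(K)=a_X(E)-a_Y(E)$ and $\lambda_E(L)=b_X(E)-b_Y(E)$, we obtain $|\lambda_E(\xi)|\le Ca_Y(E)$.

Write $\xi$ as the class of $\omega+T$, where $\omega$ is a K\"ahler form and $T$ is a positive current on $X$. By (A) and (\ref{skoda}),
\[
\lambda_E([T])\ge-\nu_E(T)\ge-Ca_X(E).
\]
Hence $\lambda_E(\omega)\le C'a_Y(E)$, with $C'$ independent of $Y$ and $E$. By (\ref{crit}), the whole sequence lies in $\Sm(\omega/2C')$, which is finite by Theorem \ref{finite}. But (\ref{mono}) shows that no model occurs twice. This is a contradiction.

It remains to count rays. On a suitable log resolution, $p^*\xi=\kappa+G$, where $\kappa$ is a K\"ahler class and $G$ is an effective $\mathbb{R}$-divisor. Fix a small $\ve>0$. For all sufficiently small $\eta\in V$, the divisor and nef class
\[
(1-\ve s)B-\ve sK_{W/X}+\ve G,\qquad(1-\ve s)\beta+\ve(\kappa+p^*\eta)
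\]
define a generalized klt pair with adjoint class $(1+\ve t)L+\ve\eta$. By (\ref{length}), an $L$-negative extremal curve has $\ve\,\eta\cdot C\ge-2n$ for all these $\eta$. Such curves have bounded integral classes, so they span finitely many rays.
\end{proof}

This proves part (ii) of Theorem \ref{main}. For part (i) we need a relative program.

\begin{lemma}\label{relative}
Let $L$ be the adjoint class of any generalized klt pair on a cohomologically factorial K\"ahler space $Y$. Let $g:Y\to Z$ be a bimeromorphic morphism to a K\"ahler space. Then a finite sequence of elementary surgeries over $Z$ makes $L$ nonnegative on every curve contracted over $Z$.
\end{lemma}
\begin{proof}
The areas of curves in $Z$ are bounded away from zero. So there is a K\"ahler class $\theta$ of degree greater than $2n$ on every curve. Add the nef and big class $g^*\theta$ to $\beta$. By (\ref{length}), every $(L+g^*\theta)$-negative extremal curve is contracted by $g$. Its contraction is therefore bimeromorphic, and gives an $L$-surgery over $Z$. The same is true at each later step. By Proposition \ref{elementary}, the process stops, and then $L+g^*\theta$ is nef.
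\end{proof}

\begin{proof}[Proof of part (i) of Theorem \ref{main}]
We first construct a small cohomologically factorial modification. In (\ref{pair}), raise all exceptional coefficients of $B$ to a number close to $1$. This gives a pair on $W$ with adjoint class $p^*L+F$, where $F\ge0$ is supported on all the exceptional divisors. Apply Lemma \ref{relative} over $X$. By the negativity lemma, $F$ is contracted. The result is a small morphism $Y\to X$, with $Y$ cohomologically factorial and $L_Y$ the pull-back of $L$.

Now let $Y\to X$ be any bimeromorphic morphism from a cohomologically factorial pair, with the same $\beta$ and the same log discrepancies. Let $X\to Z\leftarrow X^+$ be a surgery. Apply Lemma \ref{relative} to $Y\to Z$, obtaining $Y'$. At least one elementary surgery occurs, since $L_Y$ is negative on some curve contracted over $Z$. On a common resolution, (\ref{mono}) gives
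\[
L_Y=L_{Y'}+F_1=L^++F_2 ,
\]
where $F_1\ge0$ is exceptional over $Y'$ and $F_2\ge0$ is exceptional over $X^+$. Both $L_{Y'}$ and $L^+$ are nef over $Z$. The negativity lemma, applied over $X^+$ and over $Y'$, gives $F_1=F_2$.

Since $L^+$ is K\"ahler over $Z$, every curve contracted over $Y'$ is then contracted over $X^+$. So $Y'\to X^+$ is a morphism, and it again preserves log discrepancies. Repeating this, any sequence of $k$ surgeries from $X$ lifts to a sequence of at least $k$ elementary surgeries from $Y$. We start from the small modification on which the bigness hypothesis holds. Proposition \ref{elementary} then bounds $k$.
\end{proof}

\section{Application to the K\"ahler-Ricci flow}

\begin{proof}[Proof of Theorem \ref{flow}]
Whatever K\"ahler classes are chosen, the spaces form a sequence of surgeries for $L=K_X+[\chi]$. In case (a), the class $[\chi]$ is nef and big, and Theorem \ref{main} applies.

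The lifting argument at the end of Section \ref{sectterm} did not use bigness. So in cases (b) and (c) it suffices to consider elementary $K_X$-surgeries. We exhibit a nef and big class $\beta$ which descends to every model and vanishes on every contracted ray. The surgeries are then $(K_X+\beta)$-surgeries, and Proposition \ref{elementary} applies.

In case (b), let $\beta$ be the pull-back of a K\"ahler class on the Albanese torus. Each contracted ray is spanned by a rational curve, which maps to a point in the torus. By induction, the map to the torus factors through every contraction and is holomorphic on every model. Hence $\beta$ has the required properties.

In case (c), let $M$ be the hyperk\"ahler manifold. The Beauville-Bogomolov form has signature $(1,h^{1,1}(M)-1)$ on $H^{1,1}(M)$. So the positive cone contains a class $\beta$ orthogonal to the N\'eron-Severi lattice. Curve classes are dual to rational N\'eron-Severi classes, and hence $\beta$ vanishes on every curve. By \cite{Hu}, a class in the positive cone which is nonnegative on rational curves is nef. It is big by the Fujiki relation. The pull-back of $\beta$ to any resolution again vanishes on every curve. By Section \ref{sectprelim}, it descends to each bimeromorphic model with rational singularities, and it vanishes on all curves there.
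\end{proof}

\end{document}
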